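\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\font\cyr=wncyr10
\newcommand{\Sha}{\hbox{\cyr X}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\bT}{\mathbb T}
\newcommand{\bF}{\mathbf F}
\newcommand{\bL}{\mathbf L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\grm}{\mathfrak m}
\newcommand{\grg}{\mathfrak g}
\newcommand{\sq}{\mathsf q}
\newcommand{\wO}{\widehat{\cO}}
\newcommand{\wL}{\widehat{\Lambda}}
\newcommand{\HH}{\mathrm H}
\newcommand{\RG}{\mathrm R\Gamma}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\tor}{\mathrm{tor}}
\newcommand{\ac}{\mathrm{ac}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
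\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\len}{len}
\numberwithin{equation}{subsection}
\renewcommand{\theequation}{\thesubsection.\alph{equation}}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{coro}[subsubsection]{Corollary}
\newtheorem{conj}[subsubsection]{Conjecture}

\title[The BSD formula over ring class fields]{The Birch and Swinnerton-Dyer Formula for Elliptic Curves over Ring Class Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E/\Q$ be a semistable elliptic curve of conductor $N$, and let $K$ be an imaginary quadratic field in which the primes dividing $2N$ split. Let $H/K$ be a ring class extension, unramified at $N$, such that $\ord_{s=1}L(E/H,s)=[H:K]$. We prove the $p$-part of the Birch and Swinnerton-Dyer formula for $E/H$ at every prime $p\ge5$ of good reduction that splits in $K$, subject to a local condition that is vacuous if $p\nmid[H:K]$. If $E[p]$ is reducible, or if $H/K$ is a $p$-extension, then $E$ can be any curve without complex multiplication, its reduction at $p$ is arbitrary, and $p=3$ is allowed.
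\end{abstract}
\maketitle

\section{Introduction}

\subsection{The Birch and Swinnerton-Dyer conjecture}
Let $E/\Q$ be an elliptic curve of conductor $N$, and let $K$ be an imaginary quadratic field of discriminant $D<-4$ such that
\begin{equation}\label{H}
\text{every prime dividing $N$ splits in $K$.}\tag{H}
\end{equation}
Let $H$ be an extension of $K$ contained in a ring class field of conductor prime to $N$, and let $D_H$ be its discriminant. Let $\omega$ be a N\'eron differential of $E$ and put $\Omega=\int_{E(\C)}|\omega\wedge\bar\omega|$. For $E/H$ the conjecture takes the following form.

\begin{conj}[Birch and Swinnerton-Dyer]\hfill
\begin{itemize}
\item[(a)] The rank $r$ of $E(H)$ equals $\ord_{s=1}L(E/H,s)$.
\item[(b)] The group $\Sha(E/H)$ is finite, and
\begin{equation}\label{bsd}
\frac{L^{(r)}(E/H,1)\cdot|D_H|^{1/2}}{r!\cdot\Omega^{[H:K]}\cdot\Reg(E/H)}
=\frac{\#\Sha(E/H)}{(\#E(H)_\tor)^2}\prod_w c_w(E/H).
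\end{equation}
\end{itemize}
\end{conj}

\subsection{Main result}
The function $L(E/H,s)$ is the product of the $L(E/K,\chi,s)$ over the characters $\chi$ of $\Gal(H/K)$, and by \eqref{H} each factor has sign $-1$. We suppose that each factor has analytic rank one, that is,
\begin{equation}\label{rank}
\ord_{s=1}L(E/H,s)=[H:K].\tag{rank}
\end{equation}
Then $E(H)$ has rank $[H:K]$ and $\Sha(E/H)$ is finite, by the Gross--Zagier formula and Kolyvagin's method (\cite{BD}, \cite[Thm.~3.2]{Nek07}). The left side of \eqref{bsd} is a non-zero rational number. Let $p$ be an odd prime such that
\begin{equation}\label{split}
p=v\bar v\text{ splits in }K,\tag{split}
\end{equation}
and such that, with $a_q$ the trace of Frobenius at $q$,
\begin{equation}\label{tame}
\begin{gathered}
p\nmid a_q\text{ for each prime $q$ inert in $K$ whose}\\
\text{ramification index in $H$ is divisible by $p$.}
\end{gathered}\tag{tame}
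\end{equation}
The last condition is vacuous if $p\nmid[H:K]$, or if no inert prime ramifies in $H$.

\begin{thm}[$p$-part of the formula over ring class fields]\label{main}
Suppose that $E$ does not have complex multiplication and that \eqref{H}, \eqref{rank}, \eqref{split} and \eqref{tame} hold. Then the $p$-adic valuation of the right side of \eqref{bsd} is at most that of the left side. The valuations are equal in each of the following cases:
\begin{itemize}
\item[(a)] $E$ is semistable, $p\nmid N$, $p\ge5$, and $2$ splits in $K$;
\item[(b)] $E[p]$ is reducible;
\item[(c)] $\Gal(H/K)$ is killed by twice a power of $p$.
\end{itemize}
\end{thm}

The formula descends to the subfields of odd degree. For a complex cubic field this is a statement in analytic rank one or two.

\begin{coro}\label{subfield}
In each of the three cases, if $[H:K]$ is odd then the $p$-part of the Birch and Swinnerton-Dyer formula also holds for $E$ over $H\cap\mathbb R$.
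\end{coro}

The hypotheses can be checked in infinite families of unbounded rank.

\begin{coro}\label{example}
Let $E$ be the curve $y^2+y=x^3-x$, and let $K_n$ be the $n$-th layer of the anticyclotomic $\Z_{11}$-extension of $\Q(\sqrt{-7})$. For every $n$ the rank and the analytic rank of $E/K_n$ are $11^n$, and the $p$-part of \eqref{bsd} holds for all primes $p\equiv1,2,4\pmod 7$ other than $2$ and $37$.
\end{coro}

Jetchev, Skinner and Wan \cite{JSW} proved the $p$-part of the formula over $\Q$ for semistable curves of analytic rank one, at good primes $p\ge5$ with $E[p]$ irreducible. Their hypotheses were relaxed in \cite{Cas,CGLS,BCS,BSTW}, among other works. A recent preprint of OpenAI \cite{OAI} gives the whole formula for every elliptic curve over $\Q$ of analytic rank at most one. Under \eqref{rank}, this settles \eqref{bsd} when all characters of $\Gal(H/K)$ have order at most two. Theorem~\ref{main} treats characters of arbitrary order. The result of \cite{OAI} is used only for case (c) and for Corollary~\ref{subfield}.

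For characters of higher order, bounds on $\Sha$ go back to \cite{BD,Nek07}. Burns, Macias Castillo and Wuthrich \cite{BMW} verified an equivariant form of the conjecture for certain dihedral extensions. At good ordinary primes, Castella and Sano \cite{CS} study an equivariant Heegner point main conjecture over ring class extensions, and at such primes their results may overlap with (a) and (c). Case (a) includes the supersingular primes, and cases (b) and (c) include the primes of additive reduction.

Theorem~\ref{main} falls short of the full formula \eqref{bsd}. Above all, it says nothing about $p=2$ or about the primes that do not split in $K$; see Section~\ref{remarks}.

\subsection{Outline of the proof}
In \cite{JSW} the upper and lower bounds are proved over two different imaginary quadratic fields. One is chosen to suit the available main conjecture, and the other to remove Tamagawa numbers from Kolyvagin's bound. Here $K$ is part of the data, so neither choice can be made.

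To a ring class character $\chi$ we attach the determinant $F(\chi)$ of a Selmer complex and a value $\cL(\chi)$ of the $p$-adic $L$-function of Bertolini, Darmon and Prasanna \cite{BDP}. The valuations of the two sides of \eqref{bsd} differ by the sum of the numbers
$$\delta(\chi)=2\ord_p\cL(\chi)-\ord_pF(\chi).$$

We deform $\chi$ along characters of $p$-power order ramified at auxiliary inert primes. In the limit this gives power series $\bF_\chi$ and $\bL_\chi$. Kolyvagin's argument shows that $\bF_\chi$ divides $\bL_\chi^2$ up to a power of $p$, and the auxiliary primes can be chosen so that $\bF_\chi$ has non-zero reduction. The quotient is therefore integral, and its reduction depends only on that of $\chi$. It follows that $\delta(\chi)\ge0$, and that the vanishing of $\delta$ need be checked only once in each congruence class of characters.

In case (b) that check is the main conjecture for $K$, and in case (c) it is the theorem of \cite{OAI}. In case (a) it comes from a divisibility of Castella, Liu and Wan \cite{CLW}. Their theorem requires a non-split prime in the level, which \eqref{H} forbids, so we apply it to congruent forms of higher level.

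The use of tame deformations, and the idea of adding tame directions until a determinant is non-zero modulo $p$, are due to OpenAI; see \cite{OAI} and, for tame deformations, the notes \cite{BT} of Burungale and Tian. Patching Selmer groups along an ultrafilter, and importing lower bounds through congruences modulo high powers of $p$, follow Sweeting \cite{Swe}. Comparing the two sides of a main conjecture modulo $p$ goes back to Greenberg and Vatsal \cite{GV}, and in the Eisenstein anticyclotomic setting to \cite{Kriz,CGLS}.

\subsection{Organization of the paper}
Section~\ref{prelim} introduces the Selmer complexes and the tame families, and Section~\ref{control} computes their determinants. Section~\ref{cm} defines the $p$-adic $L$-functions and relates $\delta$ to \eqref{bsd}. Section~\ref{upper} proves the upper bound and the invariance under congruences. Section~\ref{mc} extracts the lower bounds from known main conjectures. Section~\ref{final} assembles the proof.

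\section{Preliminaries}\label{prelim}

\subsection{Notation}
From now on $E$ has no complex multiplication, $p$ is odd, and \eqref{H} and \eqref{split} hold. Fix an embedding of $\overline\Q\subset\C$ into $\overline\Q_p$ inducing $v$. Let $\tau$ be complex conjugation and $\epsilon$ the cyclotomic character. Frobenius elements are arithmetic, and $\sim$ means equality up to a unit. We let $\cO$ be the ring of integers of a large enough finite extension of $\Q_p$, with uniformizer $\varpi$.

Let $f=\sum a_n\sq^n$ be the newform of $E$, with Euler factors $P_\ell(\ell^{-s})^{-1}$, and let $T=T_pE$. As $D$ is prime to $Np$, the groups $G_K$ and $G_\Q$ have the same image in $\mathrm{Aut}(T)$. This image is open, by Serre's theorem.

Let $S$ be a finite set of rational primes, all split in $K$, containing those that divide $Np$. Let $\Sigma$ consist of one prime of $K$ above each $\ell\in S$, with $v\in\Sigma$. The letter $c$ denotes an integer prime to $S$.

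Write $K[m]$ for the ring class field of conductor $m$. By a \emph{ring class character} we mean a character $\chi$ of some $\Gal(K[cp^k]/K)$, with $k=0$ if $p\mid N$. We write $c_\chi p^{k_\chi}$ for its conductor and $\chi_0$ for its part of order prime to $p$. For $w\in\Sigma$ above $\ell$ put
$$\cE_w(\chi)=P_\ell\bigl(\ell^{-1}\chi(\Fr_w)^{-1}\bigr)$$
if $\chi$ is unramified at $w$, and $\cE_w(\chi)=1$ otherwise.

\subsection{Selmer complexes}
Let $G_c$ be the Galois group of the maximal extension of $K$ unramified outside $S$ and $c$. Let $M$ be a free module of finite rank with a continuous $G_c$-action, over a complete noetherian semilocal ring $R$ with finite residue fields of characteristic $p$. Following \cite{Nek06}, put
$$C_c(M)=\mathrm{Cone}\Bigl(\RG(G_c,M)\to\bigoplus_{w\in\Sigma}\RG(K_w,M)\Bigr)[-1].$$
This complex is perfect and commutes with base change. Over a residue field it has no $\HH^0$, since $v\in\Sigma$. It has no $\HH^3$ by Poitou--Tate duality, since $\bar v\notin\Sigma$. Its Euler characteristic is zero. So $C_c(M)$ is represented by a square matrix, placed in degrees $1$ and $2$.

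Let $F_c(M)\in R$ be the determinant of this matrix, defined up to a unit. It commutes with base change and is multiplicative in short exact sequences. For a prime $q\notin S$ not dividing $c$, the localization triangle gives
\begin{equation}\label{euler}
F_{cq}(M)\sim F_c(M)\prod_{w\mid q}\det\bigl(1-\Fr_w\mid M(-1)\bigr).
\end{equation}
For a ring class character we put $F(\chi)=F_{c_\chi}(T\otimes\chi)$.

\subsection{Tame families}\label{families}
Fix a non-principal ultrafilter $\cU$ on the positive integers. Limits, and the words ``almost all $n$'', refer to $\cU$. Let $\cG=\prod_\cU G_K$. Let $\wO$ be the complete unramified extension of $\cO$ with residue field $\prod_\cU\overline\F_p$. Every sequence in the completed maximal unramified extension of $\cO$ defines an element of $\wO$, which we call its limit.

An \emph{ultraprime} is a sequence $q=(q_n)$ of rational primes, inert in $K$, with $q_n\to-1$ in $\Z_p$. Sequences that agree for almost all $n$ are identified. We put $a_q=\lim a_{q_n}\in\Z_p$. The group $\Gal(K[q_n]/K[1])$ is cyclic of order $q_n+1$. Raising to the class number $h_K$ and choosing a generator therefore gives a homomorphism $\Gal(K[q_n]/K)\to\Z/(q_n+1)$.

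Let $Q$ be a finite set of ultraprimes, and put
$$Q_n=\prod_{q\in Q}q_n,\qquad\Gamma=\Z_p^Q,\qquad\Lambda=\cO[[\Gamma]],\qquad\wL=\wO[[\Gamma]].$$
Let $\grm$ be the maximal ideal of $\Lambda$. For each $j$ and almost all $n$, the homomorphisms above give a character $\Psi_n:\Gal(K[Q_n]/K)\to(\Lambda/\grm^j)^\times$. The limit is a homomorphism $\Psi:\cG\to\Gamma$. It maps the inertia group at $q$ onto $h_K$ times the $q$-th factor.

We call $Q$ a \emph{tame datum} if $\#Q\ge2$, if $a_q\ne0$ for all $q\in Q$, and if $\Psi(\Fr_w)\ne1$ for all $w\in\Sigma$. Tame data exist by the next lemma.

\begin{lem}\label{start}
Given finitely many split primes $w$ of $K$, there are infinitely many ultraprimes $q$ with $a_q\ne0$ whose character is non-trivial on every $\Fr_w$.
\end{lem}

\begin{proof}
Write $w^{h_K}=(\alpha_w)$. Class field theory identifies $\Gal(K[q_n]/K[1])$ with $\F_{q_n^2}^\times/\F_{q_n}^\times$, and $\Fr_w^{2h_K}$ with $\alpha_w/\bar\alpha_w$. So it suffices that, for some fixed $j$, this element is not a $p^j$-th power modulo $q_n$.

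Its Kummer cocycle $z_w$ is a non-zero homomorphism on $G_{K(\mu_{p^\infty})}$, and $z_w((\tau\sigma)^2)=2z_w(\sigma)$ there. Choose $\sigma$ with all $z_w(\sigma)\neq0$. The commutator subgroup of $G_{K(\mu_{p^\infty})}$ has open image in $\mathrm{SL}(T)$. Multiplying $\sigma$ by an element of it, we can assume that $\tau\sigma$ has non-zero trace on $T$. Now take primes $q_n$ whose Frobenius elements tend to $\tau\sigma$.
\end{proof}

For a ring class character $\chi$, let $\bT_\chi$ be $T\otimes\Lambda$ with the action of $\cG$ twisted by $\chi\Psi$. For a finite set $Q'\supseteq Q$ of ultraprimes, its global cohomology is defined by the complex
$$\varprojlim_j\prod\nolimits_\cU C^\bullet\bigl(G_{c_\chi Q'_n},\,T\otimes(\Lambda/\grm^j)(\chi\Psi_n)\bigr).$$
Local cohomology is defined in the same way (compare \cite{Swe}).

Cochains are exact in the finite coefficient module, and the orders of the cohomology groups are bounded independently of $n$. Hence these complexes are perfect over $\Lambda$, and modulo $\grm^j$ they are quasi-isomorphic to the $n$-th complex for almost all $n$. Local duality and Poitou--Tate duality hold for them, since they hold modulo $\grm$.

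Over quotients and localizations of $\Lambda$ we define cohomology by base change. Then $\HH^1$ embeds into the cohomology of the abstract group $\cG$. This is clear for finite coefficients, and follows in general by compactness and localization. The same constructions apply to the constituents of $E[p]$.

Taking $Q'=Q$ gives a complex $C(\bT_\chi)$, the limit of the complexes $C_{c_\chi Q_n}$. We write $\bF_\chi\in\Lambda$ for its determinant.

\subsection{Kolyvagin ultraprimes}\label{kolprimes}
Let $Q$ be a tame datum. A \emph{Kolyvagin ultraprime} is an ultraprime $\lambda$ with $a_\lambda=0$. Its decomposition group in $\cG$ acts trivially on $\bT_\chi$. Since $\lambda_n^2\to1$, the local cohomology is that of the group $\Z_p^2$ generated by a tame generator $\sigma_\lambda$ and the Frobenius $\Fr_\lambda$ over $K$ that fixes $K[\lambda_n]$. So the maps
$$u(x)=x(\Fr_\lambda),\qquad s(x)=x(\sigma_\lambda)$$
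identify $\HH^1(K_\lambda,\bT_\chi)$ with $\bT_\chi\oplus\bT_\chi$.

We use four local conditions at $\lambda$: unramified ($s=0$), transverse ($u=0$), strict and relaxed. As subcomplexes, each contains $\HH^0$ and has no $\HH^2$. The Tate pairing for $T/p^j$ is symmetric and $\tau$-invariant, and the first two conditions are isotropic. Hence
\begin{equation}\label{symm}
\langle x,\tau y\rangle_\lambda=B(u(x),s(y))+B(u(y),s(x))
\end{equation}
for a perfect bilinear form $B$ on $\bT_\chi$. Modulo $\varpi$, this description holds for any ultraprime $\lambda\notin Q$ with $p\mid a_\lambda$.

Let $\cN\subset\cG$ be the subgroup on which $\chi$, $\Psi$ and the action on $T$ are trivial. By the Chebotarev theorem, applied for each $n$, every $\sigma\in\cN$ gives a new Kolyvagin ultraprime at which $u(x)=x((\tau\sigma)^2)$ for all classes $x$ with a given ramification set.

\begin{lem}\label{cheb}
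Let $k$ be the residue field of a prime of $\Lambda$ of height one, and let $M$ be a simple constituent of $\bT_\chi\otimes k$. Let $x_1,\dots,x_e$ be linearly independent classes in $\HH^1(\cG,M)$. Then
$$\cN\to M^e,\qquad\sigma\mapsto\bigl(x_i((\tau\sigma)^2)\bigr)_i$$
is a homomorphism whose image spans $M^e$. If $e=\dim M$, some element of the image is a basis of $M$.
\end{lem}

\begin{proof}
The module $M$ is absolutely simple: in characteristic zero by Serre's theorem, and in characteristic $p$ because $E[p]$ is odd. Since $\#Q\ge2$, some inertia element at some $q\in Q$ acts on $M$ by a scalar of infinite order. It acts on the conjugate $M^\tau$ by the inverse scalar, so $M\not\cong M^\tau$. It is also central in $\cG/\cN$, so $\HH^1(\cG/\cN,M)=0$. Thus the $x_i$ remain independent on $\cN$.

It follows that the vectors $(x_i(\sigma),x_i(\tau\sigma\tau))_i$ span the whole semisimple module $M^e\oplus(M^\tau)^e$. Adding the two halves gives the first assertion. If $e=\dim M=2$, the determinant is a non-zero quadratic form on $M^2$. By polarization it cannot vanish on a subgroup that spans.
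\end{proof}

\section{A Control Theorem}\label{control}

\subsection{Self-dual local conditions}
Let $R$ be a discrete valuation ring. Let $M$ be either an $R$-lattice with a $G_c$-action or the base change to $R$ of a tame family. In the second case we count the members of $Q$ among the primes dividing $c$. Assume that $M^\tau\cong\Hom(M,R(1))$ and that $\HH^0(K_w,M)=0$ for all $w$ above $S$ or $c$.

For these $w$ let $\cF_w\subset\HH^1(K_w,M)$ be a saturated submodule, equal to $\HH^1(K_w,M)$ if $w\nmid p$. Assume that $\cF_w$ is the orthogonal complement of $\tau\cF_{\bar w}$. Let $C_\cF$ be the Selmer complex with local conditions $\cF_w[-1]$, and put $\cF_\Sigma=\bigoplus_{w\in\Sigma}\cF_w$.

\subsection{The control theorem}

\begin{thm}\label{thm:control}
Let $P$ be a complement to the torsion in $\HH^1(C_\cF)$. Suppose that $P\to\cF_\Sigma$ is injective with cokernel of finite length. Then $F_c(M)\ne0$, and its valuation is
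$$\len\HH^2(C_\cF)_\tor-2\len\HH^1(C_\cF)_\tor+2\len(\cF_\Sigma/P)+\sum_{w\mid c}\len\HH^2(K_w,M).$$
\end{thm}

\begin{proof}
Poitou--Tate duality, followed by $\tau$, gives $C_\cF\cong\mathrm{RHom}(C_\cF,R)[-3]$. So the free quotient of $\HH^2(C_\cF)$ is $\Hom(P,R)$, and $\HH^3(C_\cF)$ has the same length as $\HH^1(C_\cF)_\tor$.

We pass from $C_\cF$ to $C_c(M)$ by three exact triangles and follow the Euler characteristic. Making the conditions on $\Sigma$ strict removes $P$ from degree $1$ and puts $\cF_\Sigma/P$ in degree $2$. Relaxing the conditions on $\overline\Sigma$ is the dual operation; it replaces $\Hom(P,R)$ in degree $2$ by $\mathrm{Ext}^1(\cF_\Sigma/P,R)$. Relaxing the condition at $w\mid c$ adds $\HH^2(K_w,M)$ in degree $2$. So $C_c(M)$ has torsion cohomology, and the alternating sum of the lengths is the stated number. This sum is the valuation of $F_c(M)$.
\end{proof}

\section{CM Points and Anticyclotomic $p$-adic $L$-functions}\label{cm}

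\subsection{CM points}
Let $N'$ be a high enough power of the product of the primes in $S\setminus\{p\}$. Let $\mathfrak N'$ be the ideal supported on $\Sigma$ with $\cO_K/\mathfrak N'\cong\Z/N'$. Let $\mathcal X$ be the ordinary locus of $X_0(N')$ over $\Q_p$. For $m=cp^k$, the curve $\C/\cO_m$ with its $\mathfrak N'$-torsion defines a point $x_m\in\mathcal X$, rational over $K[m]$. Here $\cO_m$ is the order of conductor $m$.

The canonical subgroup gives a map $\iota:\mathcal X\to X_0(N)$. Let $\pi:X_0(N)\to E$ be a parametrization with $\pi(\infty)=0$, and write $\pi^*\omega=c_Ef\,d\sq/\sq$. Put $\log_f=c_E^{-1}\log_\omega$. The points $y_m=\pi(\iota(x_m))\in E(K[m])$ are the usual Heegner points. For $\chi$ of conductor $m$, put
$$y_\chi=\sum_{\sigma\in\Gal(K[m]/K)}\chi(\sigma)\,y_m^\sigma.$$

\subsection{The measures}
Let $g=\sum b_n\sq^n$ be a modular form of weight two and trivial character, with level supported on $S$ and coefficients in $\Z_p$. Put
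$$g^\flat=\sum_{(n,S)=1}n^{-1}b_n\sq^n.$$
This is a limit of powers of $\theta=\sq\,d/d\sq$ applied to the $S$-depletion of $g$. It is a $p$-adic modular form of weight zero, that is, an integral function on $\mathcal X$.

Expanding $g^\flat$ in Serre--Tate coordinates at the conjugates of $x_c$ gives a measure
$$\cL_c(g)\in\wO[[\Gal(K[cp^\infty]/K)]],$$
as in \cite[\S3]{CH}; see also \cite{BDP,Hsieh}. We use the following properties of the construction.
\begin{itemize}
\item[(M1)] If $g_1^\flat\equiv g_2^\flat\pmod p$, then $\cL_c(g_1)\equiv\cL_c(g_2)\pmod p$.
\item[(M2)] If $\chi$ has finite order and the $p$-part of its conductor is $p^k$, then
$$\grg(\chi)\cdot\chi(\cL_c(g))=\sum_{\sigma\in\Gal(K[cp^k]/K)}\chi(\sigma)\,g^\flat(x^\sigma_{cp^k}).$$
Here $\grg(\chi)$ is the Gauss sum of the character $\chi_v$ of $(\Z/p^k)^\times$, multiplied by the value of $\chi$ at a fixed element. In particular $\grg(\chi)\grg(\chi^{-1})\sim p^k$.
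\item[(M3)] If $\xi$ equals $\epsilon^{-j}$ on the inertia group at $v$, with $j\ge1$, then $\chi\xi(\cL_c(g))$ is the sum over $\mathrm{Pic}(\cO_c)$, weighted by $\chi\xi$, of the CM values of the twist of $\theta^jg^\flat$ by $\chi_v^{-1}$.
\end{itemize}
For a ring class character we put $\cL(\chi)=\chi(\cL_{c_\chi}(f))$.

\subsection{A formula for $\cL(\chi)$}
The next result is the formula of \cite{BDP} for an arbitrary reduction type. The argument is that of \cite[\S4]{BT}.

\begin{prop}\label{bdp}
For every ring class character $\chi$,
$$\grg(\chi)\cL(\chi)=\prod_{w\in\Sigma}\cE_w(\chi)\cdot\log_fy_\chi.$$
The same identity holds for $\chi(\cL_c(f))$, for any multiple $c$ of $c_\chi$, if $y_\chi$ is formed with the points of conductor $cp^{k_\chi}$.
\end{prop}

\begin{proof}
Let $\Phi=\log_f\circ\,\pi\circ\iota$. An open disc mapping to $E$ lands in one of the discs that make up the complement of the skeleton, and on such a disc the logarithm is a power series. So $\Phi$ is analytic on each residue disc of $\mathcal X$, with differential $f\,d\sq/\sq$.

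For $\ell\in S$ let $V_\ell$ be the operator on functions given by dividing by the subgroup of order $\ell$ of the level structure, or by the canonical subgroup if $\ell=p$. It acts on expansions by $\sq\mapsto\sq^\ell$. Hence $\Phi^\flat=\prod_{\ell\in S}P_\ell(V_\ell/\ell)\Phi$ has the same differential as $f^\flat$.

Let $U$ be the operator that sums a function over the $p$ quotients by non-canonical subgroups of order $p$. These quotients lie in a single residue disc. We have $UV_p=p$ and $Uf^\flat=0$. The Hecke relation says that $(U+V_p)\Phi=a_p\Phi$ if $p\nmid N$, and that $U\Phi=a_p\Phi$ if $p\mid N$. In both cases $U\Phi^\flat=0$. So $\Phi^\flat-f^\flat$ is constant on residue discs and killed by $U$, and therefore vanishes.

On the conjugates of $x_{cp^k}$, the operator $V_\ell$ acts as $\Fr_w$ for $w\in\Sigma$ above $\ell$, unless $\ell=p$ and $k>0$. In that case $V_p$ lowers the conductor, so the terms containing it vanish when summed against $\chi$. Now apply (M2).
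\end{proof}

\subsection{Comparison with the Birch and Swinnerton-Dyer formula}
When $\cL(\chi)$ and $F(\chi)$ are non-zero, put $\delta(\chi)=2\ord_p\cL(\chi)-\ord_pF(\chi)$. We assume that the conductor of $H$ has the form $cp^k$ with $c$ prime to $S$.

\begin{prop}\label{defect}
Suppose \eqref{rank} holds. Then $\cL(\chi)$ and $F(\chi)$ are non-zero for all characters $\chi$ of $\Gal(H/K)$. The valuation of the left side of \eqref{bsd}, minus that of the right side, equals $\sum_\chi\delta(\chi)$.
\end{prop}

\begin{proof}
Let $r=[H:K]$ and $\Delta=\Gal(H/K)$, and let $z_1,\dots,z_r$ be a basis of $E(H)$ modulo torsion. The Gross--Zagier formula \cite[Thm.~1.1]{CST} states that
\begin{equation}\label{gz}
L'(E/K,\chi,1)=\frac{\Omega}{c_E^2\,|D|^{1/2}\,c_\chi p^{k_\chi}}\,\langle y_\chi,y_{\chi^{-1}}\rangle_K,
\end{equation}
where the height is taken relative to $K$. So the $y_\chi$ form a basis of $E(H)\otimes\overline\Q$. Write $\bigwedge_\chi y_\chi=I\cdot\bigwedge_iz_i$; then $I^2\in\Q$. We have $|D_H|^{1/2}=\prod_\chi|D|^{1/2}c_\chi p^{k_\chi}$, and heights over $H$ are $r$ times those over $K$. Hence the left side of \eqref{bsd} is $\pm c_E^{-2r}r^{-r}I^2$.

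The numbers $\log_\omega z_i$ are linearly independent over $\overline\Q$. Indeed, by the $p$-adic analytic subgroup theorem \cite{FP}, a relation would put a multiple of $(z_i)$ in a proper abelian subvariety of $E^r$ (compare \cite{BSW}). Thus $\log_fy_\chi\ne0$, and so $\cL(\chi)\ne0$.

Put $R_v=\det(\log_\omega z_i^\sigma)_{i,\sigma}$. Then $I\,R_v=\det(\chi^{-1}(\sigma))\prod_\chi\log_\omega y_\chi$, and the square of the last determinant is $\pm r^r$. So $R_v\ne0$, and the left side of \eqref{bsd} equals
\begin{equation}\label{lhs}
\pm R_v^{-2}\prod_\chi(\log_fy_\chi)^2.
\end{equation}

Now apply Theorem~\ref{thm:control} to $M=T\otimes\Z_p[\Delta]$ over $\Z_p$, with the Kummer conditions. Here $\HH^1(C_\cF)=E(H)\otimes\Z_p$, and $\HH^2(C_\cF)_\tor$ is dual to $\Sha(E/H)[p^\infty]$. For a prime $w'$ of $H$, the volume of $E(H_{w'})$ with respect to $\omega$ is $c_{w'}/L_{w'}(E/H,1)$. The discriminant of $H\otimes_KK_v$ has valuation $\sum_\chi k_\chi$. Therefore
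\begin{align*}
\len(\cF_\Sigma/P)={}&\sum_{w'\mid\Sigma}\ord_pc_{w'}+\sum_\chi\sum_{w\in\Sigma}\ord_p\cE_w(\chi)\\
&+\ord_pR_v-\frac12\sum_\chi k_\chi.
\end{align*}

On the other hand, $C_c(M)$ is given by a matrix over $\Z_p[\Delta]$, so its determinant over $\Z_p$ is $\prod_\chi F_c(T\otimes\chi)$. By \eqref{euler} this is $\prod_\chi F(\chi)\prod_{w'\mid c}L_{w'}(E/H,1)^{-1}$. The second product accounts exactly for the last term in Theorem~\ref{thm:control}. The Tamagawa numbers above $\Sigma$ and above $\overline\Sigma$ agree. So $\sum_\chi\ord_pF(\chi)$ is the valuation of the right side of \eqref{bsd} plus
$$2\ord_pR_v+\sum_\chi\Bigl(2\sum_{w\in\Sigma}\ord_p\cE_w(\chi)-k_\chi\Bigr).$$
Comparing this with \eqref{lhs} and Proposition~\ref{bdp} gives the result.
\end{proof}

\section{Upper Bounds in Tame Families}\label{upper}

Let $\chi$ be a ring class character and $Q$ a tame datum. Put
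$$\bL_\chi=\lim_n\chi\Psi_n\bigl(\cL_{c_\chi Q_n}(f)\bigr)\in\wL.$$
For an inert prime $q\nmid m$, the trace of $y_{mq}$ to $K[m]$ is $a_qy_m$. Together with Proposition~\ref{bdp} and \eqref{euler}, this gives the values at the trivial character of $\Gamma$:
\begin{equation}\label{bottom}
\bL_\chi(\mathbf 1)\sim\cL(\chi)\prod_{q\in Q}a_q,\qquad\bF_\chi(\mathbf 1)\sim F(\chi)\prod_{q\in Q}a_q^2.
\end{equation}

\subsection{Local conditions}\label{loccond}
After inverting $p$, the local complexes of $\bT_\chi$ at $c_\chi$ and at $Q$ are acyclic. At $c_\chi$, inertia acts by a non-trivial character of finite order. At $q\in Q$, the two tame generators commute in the limit, and $\Fr_q-1$ has determinant $-a_q^2\ne0$.

Let $w$ lie above $S$. Let $J_0$ be a completion of $K[c_\chi p^{k_\chi}]$ above $w$, and let $J_\infty=\bigcup J_i$ be its unramified $\Z_p$-extension. Since $\Psi(\Fr_w)\ne1$, the character $(\chi\Psi)^{-1}$ makes $\Lambda[1/p]$ flat over $\Z_p[[\Gal(J_\infty/K_w)]]$. Let
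$$\cF_w\subset\HH^1(K_w,\bT_\chi)[1/p]$$
be the base change of $\varprojlim E(J_i)\widehat\otimes\Z_p$. For $w\nmid p$ it is the whole group.

For $w\mid p$, local duality embeds the quotient by $\cF_w$ in the base change of $\varprojlim\Hom(p\cO_{J_i},\Z_p)$, which is torsion-free. So $\cF_w$ is saturated. It has rank one in a module of rank two, and Kummer images are isotropic. Hence these conditions are self-dual in the sense of Section~\ref{control}.

For $w\in\Sigma$, reduction gives an exact sequence
\begin{equation}\label{red}
0\to\widehat\cF_w\to\cF_w\to\overline\cF_w\to0,
\end{equation}
where $\overline\cF_w$ is torsion with characteristic ideal $(\cE_w(\chi\Psi))$. To see this, note that the component groups are bounded in the tower. The identity component of the special fibre contributes the coinvariants of its $p$-adic Tate module twisted by $\chi\Psi$. These vanish after inverting $p$ if $\chi$ is ramified at $w$. Otherwise their characteristic ideal is $(\cE_w(\chi\Psi))$, because at $w=v$ the factors of $\cE_v$ not seen by this Tate module are units of $\Lambda[1/p]$.

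The module $\widehat\cF_w$ vanishes for $w\nmid p$. For $w=v$, the logarithm identifies it with the base change of $\varprojlim\cO_{J_i}$. The resolvent map $\cO_{J_i}\otimes\wO\to\wO[\Gal(J_i/K_v)]$ is injective, and its cokernel is killed by the different, which is independent of $i$. So the map $z\mapsto\sum_\sigma\chi\Psi(\sigma)\log_fz^\sigma$ induces an isomorphism
\begin{equation}\label{resolvent}
\widehat\cF_v\otimes_\Lambda\wL\cong\wL[1/p].
\end{equation}

\subsection{The Kolyvagin system}
For each finite set $m$ of Kolyvagin ultraprimes there is a class $\kappa_m$ in the global $\HH^1$ of $\bT_\chi[1/p]$, formed with $Q'=Q\cup m$, such that:
\begin{itemize}
\item[(K1)] $\kappa_m$ lies in $\cF_w$ for all $w$ above $S$;
\item[(K2)] at $\lambda\in m$ we have $u(\kappa_m)=0$, and $s(\kappa_m)$ is the image of $u(\kappa_{m\setminus\lambda})$ under an automorphism of $\bT_\chi$;
\item[(K3)] if $\bL_\chi\neq0$, then $\cF_\Sigma/\Lambda[1/p]\kappa_\emptyset$ is torsion, and $\bL_\chi$ generates its characteristic ideal in $\wL[1/p]$.
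\end{itemize}

This is Kolyvagin's construction, as in \cite[\S\S3--6]{Gross} and \cite[\S1.7]{How}. We recall it to show that the denominators do not depend on $n$.

Fix $j$, put $b=c_\chi p^{k_\chi}Q_n$ and $m_n=\prod_{\lambda\in m}\lambda_n$, and let
$$Y=\prod_{\lambda\in m}\Bigl(\sum_{i=1}^{\lambda_n}i\sigma_\lambda^i\Bigr)y_{bm_n}.$$
For almost all $n$ and all $g\in G_{K[b]}$, the norm relations give $(g-1)Y=p^jZ_g$ with $Z_g\in E(K[bm_n])$. Let $p^e$ kill the finite group $E(K^{\mathrm{ab}})[p^\infty]$, and choose $Y'$ with $p^jY'=Y$. Then $g\mapsto p^e((g-1)Y'-Z_g)$ is a well-defined cocycle with values in $E[p^j]$. We corestrict it to $K$ with the twist $\chi\Psi_n$, pass to the limit in $n$ and $j$, and divide by $p^e$. The result is $\kappa_m$.

The extension $K[bm_n]/K[b]$ is unramified above $S$. So the local image of the cocycle in $\HH^1(\cdot,E)$ is killed by the order of the geometric component group. Points on the identity component are universal norms in unramified extensions. This gives (K1).

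Property (K2) is the computation at $\lambda_n$ made in the references. It uses the congruence $y_{bm_n}\equiv\mathrm{Frob}(y_{bm_n/\lambda_n})$, which holds at every prime above $\lambda_n$, and the automorphism is $\pm\mathrm{Frob}$ on $T$.

Finally, $\kappa_\emptyset$ is the limit of the twisted Kummer classes of the $y_b$. The class $\cE_v(\chi\Psi)\kappa_\emptyset$ lies in $\widehat\cF_v$. Its image under \eqref{resolvent} is the limit of $\cE_v(\chi\Psi_n)\sum_\sigma\chi\Psi_n(\sigma)\log_fy_b^\sigma$. So (K3) follows from \eqref{red} and Proposition~\ref{bdp}.

\subsection{Divisibility away from $p$}

\begin{prop}\label{koly}
If $\bL_\chi\ne0$, then $\bF_\chi\ne0$, and $\bF_\chi$ divides $\bL_\chi^2$ in $\wL[1/p]$.
\end{prop}

\begin{proof}
Let $R$ be the localization of $\Lambda$ at a prime of height one not containing $p$. Let $k$ be its residue field, and put $M=\bT_\chi\otimes R$. Let $C_m$ be the Selmer complex with the conditions $\cF_w$ above $S$ and the transverse conditions on $m$. It is self-dual. Since $M\otimes k$ has no invariants, it is represented by a square matrix in degrees $1$ and $2$, of size $d=\dim\HH^1(C_m\otimes k)$. We prove the following by induction on $d$.

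\smallskip
\noindent\emph{Claim. If $\kappa_m\ne0$, then $\HH^1(C_m)$ has rank one, and}
$$\len\HH^2(C_m)_\tor\le2\len\bigl(\HH^1(C_m)/R\kappa_m\bigr).$$

The hypothesis forces $d\ge1$. If $d=1$, the matrix is zero and there is nothing to prove. Suppose $d\ge2$. Write $\kappa_m$ as an element of valuation $a$ times a primitive vector $z$. By Lemma~\ref{cheb} there is a Kolyvagin ultraprime $\lambda$ at which $u:\HH^1(C_m\otimes k)\to M\otimes k$ is onto and $u(z)$ is primitive. Put $m'=m\cup\{\lambda\}$.

By global reciprocity, relaxing the condition at $\lambda$ adds no classes over $k$. So $\HH^1(C_{m'}\otimes k)$ is the kernel of $u$, of dimension $d-2$. By (K2) we have $s(\kappa_{m'})\ne0$, so the claim applies to $m'$. Let $z'$ generate $\HH^1(C_{m'})$, and let $a'$ be the valuation of $\kappa_{m'}/z'$. By (K2) again, $s(z')$ is an element of valuation $a-a'$ times a primitive vector.

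Let $C^+$ be the complex relaxed at $\lambda$. The complex strict at $\lambda$ has no $\HH^1$, since $s(z')\ne0$. By duality $\HH^2(C^+)$ is torsion, say of length $t$, and $\HH^1(C^+)$ has rank two. The kernel of $u$ on $\HH^1(C^+)$ is $Rz'$, and $u(z)$ is primitive, so $z,z'$ is a basis. Hence $\HH^1(C_m)=Rz$, and there are exact sequences
\begin{gather*}
0\to M/Rs(z')\to\HH^2(C_m)\to\HH^2(C^+)\to0,\\
0\to M/Ru(z)\to\HH^2(C_{m'})\to\HH^2(C^+)\to0.
\end{gather*}

The free quotients of the middle terms are dual to $Rz$ and to $Rz'$. The maps from $M$ to these quotients are given by pairing with $u(z)$ and with $s(z')$. The first is onto, and the second has cokernel of length $a-a'$. Thus the torsion submodules of $\HH^2(C_m)$ and $\HH^2(C_{m'})$ have lengths $t+(a-a')$ and $t-(a-a')$. The second is at most $2a'$, so the first is at most $2a$. This proves the claim.

Now take $m=\emptyset$. By (K3), the class $\kappa_\emptyset$ has non-torsion image in $\cF_\Sigma$. Theorem~\ref{thm:control} and the claim show that the valuation of $\bF_\chi$ in $R$ is at most $2\len(\cF_\Sigma\otimes R/R\kappa_\emptyset)$. The proposition follows from (K3).
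\end{proof}

\subsection{Vanishing of the $\mu$-invariant}

\begin{prop}\label{mu}
Suppose that $\chi$ has order prime to $p$ and that $\cL(\chi)\ne0$. Then every tame datum is contained in one for which $\varpi\nmid\bF_\chi$.
\end{prop}

\begin{proof}
Let $R=\Lambda_{(\varpi)}$, with residue field $k$. Over $R$, the local complexes at $c_\chi$ and at $Q$ are acyclic, because inertia acts by scalars that are non-trivial in $k$. So $C(\bT_\chi)\otimes R$ is self-dual. Since $\Psi(\Fr_w)\neq1$, the module $\bT_\chi\otimes k$ has no local invariants at $w\in\Sigma$.

Let $M$ be a simple constituent of $\bT_\chi\otimes k$, and let $M'$ be the conjugate of its Tate dual. Then $M'=M$ if $E[p]$ is irreducible, and otherwise $M'$ is the other constituent. The groups $\HH^1(C(M))$ and $\HH^1(C(M'))$ consist of global classes and have the same dimension $d$. If $d=0$, then $\varpi\nmid\bF_\chi$. So it suffices to show that if $d>0$, adding one ultraprime lowers $d$.

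\emph{Step 1: $d\ge\dim M$.} Otherwise $\dim M=2$ and $d=1$. Choose a Kolyvagin ultraprime at which the non-zero class $x$ has $u(x)\ne0$. The complex strict there has no $\HH^1$ over $k$. By duality, the relaxed complex over $R$ is a free module $Y$ of rank two placed in degree $1$. So $C(\bT_\chi)\otimes R$ is represented by $s:Y\to\bT_\chi\otimes R$.

We have $\det s\ne0$, by \eqref{bottom} and Proposition~\ref{koly}. By reciprocity and \eqref{symm}, the form $B(us^{-1}\cdot,\cdot)$ is alternating. As the rank is two, $u=\beta As$ for a scalar $\beta$ in the fraction field and some $A\in\mathrm{GL}_2(R)$. If $\beta\in R$, then $s(x)=0$ forces $u(x)=0$. If $\beta\notin R$, then $s\equiv0$, so $d=2$. Both are contradictions.

\emph{Step 2: the new ultraprime.} By Step 1 and Lemma~\ref{cheb}, there is $\sigma\in\cN$ such that evaluation at $(\tau\sigma)^2$ maps $\HH^1(C(M))$ onto $M$ and $\HH^1(C(M'))$ onto $M'$. When $M\ne M'$, we use here that a group is not the union of two proper subgroups.

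The commutator subgroup of $\Gal(\overline\Q/K^{\mathrm{ab}}(E[p]))$ has open image in $\mathrm{SL}(T)$, and all these cocycles vanish on it. Multiply $\sigma$ by an element of it so that $\tau\sigma$ has non-zero trace on $T$. Let $q$ be a new ultraprime with this Frobenius. Then $a_q\ne0$ and $p\mid a_q$.

By reciprocity against $\HH^1(C(M'))$, relaxing the condition at $q$ adds no classes for $M$. So the relaxed classes with $u=0$ at $q$ form a space of dimension $d-\dim M$.

\emph{Step 3: the new family.} Let $\Lambda'=\Lambda[[t]]$ be the ring attached to $Q\cup\{q\}$. Let $R'$ be the localization of $\Lambda'/\varpi$ at $(t)$, whose residue field is $k$. Consider the Selmer complex of the deformation of $M$ over $R'$. Its $\HH^1$ is free, of rank the new value $d'$ of $d$, and modulo $t$ it injects into the space of relaxed classes for $M$.

A cocycle $x$ over $R'$ satisfies
$$(\sigma_q-1)\,x(\Fr_q)=(\Fr_q-1)\,x(\sigma_q)=0,$$
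and $\sigma_q-1$ is a non-zero scalar. So $x(\Fr_q)=0$. By Step 2, $d'\le d-\dim M$.
\end{proof}

\subsection{Congruent characters}
Call $\chi$ \emph{admissible} if $p\nmid a_q$ for every inert prime $q$ dividing $c_\chi/c_{\chi_0}$.

\begin{thm}\label{rigid}
Let $\chi$ be admissible, with $\cL(\chi)\ne0$ and $\cL(\chi_0)\ne0$. There is a tame datum for which $\varpi\nmid\bF_\chi$ and $U_\chi=\bL_\chi^2/\bF_\chi$ lies in $\wL$. Moreover $F(\chi)\ne0$ and
$$\delta(\chi)=\ord_pU_\chi(\mathbf 1)\ge0.$$
Finally, $\delta(\chi)=0$ if and only if $\delta(\chi_0)=0$.
\end{thm}

\begin{proof}
The character $\chi/\chi_0$ has $p$-power order, so it is tamely ramified away from $p$. Hence $c_\chi/c_{\chi_0}$ is a product of distinct primes $q\nmid c_{\chi_0}$. Each is either inert with $q\equiv-1$, or split as $w\bar w$ with $q\equiv1\pmod p$. Put
$$e_q=a_q\qquad\text{or}\qquad e_q=a_q-\chi_0\Psi(\Fr_w)-\chi_0\Psi(\Fr_{\bar w})$$
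accordingly. By Lemma~\ref{start} and Proposition~\ref{mu}, we can choose $Q$ so that $\Psi(\Fr_w)\neq1$ for these $w$ and so that $\varpi\nmid\bF_{\chi_0}$. Then no $e_q$ is divisible by $\varpi$.

Since $\chi\equiv\chi_0\pmod\varpi$, the norm relations and \eqref{euler} give, up to units,
$$\bL_\chi\equiv\bL_{\chi_0}\prod_qe_q,\qquad\bF_\chi\equiv\bF_{\chi_0}\prod_qe_q^2\pmod\varpi.$$
So $\varpi\nmid\bF_\chi$. By \eqref{bottom} and Proposition~\ref{koly}, both $U_\chi$ and $U_{\chi_0}$ lie in $\wL$. Their reductions agree up to a unit, so one is a unit exactly when the other is. The remaining assertions follow from \eqref{bottom}.
\end{proof}

\section{Main Conjectures}\label{mc}

Let $\Gamma_K$ and $\Gamma^\ac$ be the Galois groups of the $\Z_p^2$-extension and of the anticyclotomic $\Z_p$-extension of $K$. Let $\Lambda_K$ and $\Lambda^\ac$ be their Iwasawa algebras over $\cO$, with the tautological Galois actions. Let $1+X$ generate the kernel of $\Gamma_K\to\Gamma^\ac$. Write $\cL^\ac(g,\chi)\in\wO[[\Gamma^\ac]]$ for the projection of $\cL_{c_\chi}(g)$ twisted by $\chi$.

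Define $F^v_c(M)$ like $F_c(M)$, with $\{v\}$ in place of $\Sigma$. Suppose $M$ is the tensor product of a lattice with $\Lambda^\ac$. For $w\in\Sigma\setminus\{v\}$ put
$$\gamma_w(M)=\frac{\det(1-\Fr_w\mid M[1/p]_{I_w}(-1))}{\det(1-\Fr_w\mid M[1/p]^{I_w})}.$$
The numerator and the denominator generate the characteristic ideals of the local $\HH^2$ and $\HH^1$. Both are non-zero modulo $\varpi$, because $w$ is finitely decomposed in the anticyclotomic extension. Hence
\begin{equation}\label{gamma}
F_c^v(M)\sim F_c(M)\prod_{w\in\Sigma\setminus\{v\}}\gamma_w(M).
\end{equation}

\subsection{The reducible case}
Let $\nu$ be a character of $G_c$ of finite order. Let $\cL^{\mathrm{Katz}}_c(\nu)\in\wO[[\Gamma_K]]$ be Katz's $p$-adic $L$-function \cite[II.4.14]{dS}, without the Euler factors at $S$ and $c$. Let $\xi$ be a character of $\Gamma_K$ equal to $\epsilon^{-a}$ and $\epsilon^b$ on the inertia groups at $v$ and $\bar v$, with $a\ge b\ge1$. Up to factors interpolated by a unit, the value of $\cL^{\mathrm{Katz}}_c(\nu)$ at $\xi$ is
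\begin{equation}\label{katz}
\Bigl(\frac{\Omega_p}{\Omega_\infty}\Bigr)^{a+b}a!\Bigl(\frac{2\pi}{\sqrt{|D|}}\Bigr)^{b-1}\gamma_v^{-1}\,L^{Sc}\bigl((\nu\xi)^{-1}\epsilon,0\bigr).
\end{equation}
Here $\Omega_p$ and $\Omega_\infty$ are the CM periods, and $\gamma_v$ is Tate's $\gamma$-factor of this $L$-function at $v$.

\begin{thm}[Rubin, Johnson-Leung--Kings]\label{gl1}
We have $F_c^v(\Lambda_K\otimes\nu)\sim\cL_c^{\mathrm{Katz}}(\nu)$.
\end{thm}

This is the two-variable main conjecture of \cite{Rubin}. For arbitrary $\nu$ and $p$ it is proved in terms of elliptic units in \cite[Thm.~5.2]{JLK}. The Coleman map at $v$ turns that statement into the one above \cite[Ch.~III]{dS}.

Suppose now that $E[p]$ has semisimplification $\psi\oplus\psi^{-1}\epsilon$. We lift $\psi$ to a $\Z_p^\times$-valued Dirichlet character, unramified outside $S$. The Eisenstein series
$$G=\sum_{(md,S)=1}\psi(m)\psi^{-1}(d)\,d\,\sq^{md}$$
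then satisfies $G^\flat\equiv f^\flat\pmod p$. For the next computation without the twist by $\chi$, compare \cite{Kriz} and \cite[\S2]{CGLS}.

\begin{prop}\label{eis}
For a ring class character $\chi$ and $c=c_\chi$, we have $F_c(\psi\chi)\sim\chi(\cL_c(G))$.
\end{prop}

\begin{proof}
Let $\xi$ be a character of $\Gamma^\ac$ equal to $\epsilon^{-j}$ on the inertia group at $v$, with $j\ge1$. At CM points, $\theta$ agrees with the Maass--Shimura operator up to periods. By (M3), the value of $\cL^\ac(G,\chi)$ at $\xi$ is therefore $(\Omega_p/\Omega_\infty)^{2j}$ times a weighted sum of CM values of the $(j-1)$-st Maass--Shimura derivative of
$$\sum_{m,d\ge1}\phi_1(m)\phi_2(d)\,d\,\sq^{md}.$$
Here $\phi_1=\psi\chi_v^{-1}$ and $\phi_2=\psi^{-1}\chi_v^{-1}$ are taken modulo an integer $A$ whose set of prime factors is $S$.

Put $\hat\phi_2(n)=A^{-1}\sum_{d\bmod A}\phi_2(d)e^{-2\pi idn/A}$. By Poisson summation, the derivative at a point $z$ of the upper half plane is
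$$\frac{j!}{2(2\pi i)^2(-4\pi\,\mathrm{Im}\,z)^{j-1}}\sum_{m,n}\phi_1(m)\hat\phi_2(n)\frac{(m\bar z+n/A)^{j-1}}{(mz+n/A)^{j+1}},$$
summed in Hecke's sense. At our CM points, $m$ is the coordinate of the lattice along $\overline\Sigma$, and $n/A$ is the coordinate along $\Sigma$.

The weighted sum is thus Tate's zeta integral for $L((\psi\chi\xi)^{-1}\epsilon,0)$. The test function is $\phi_1$ on $\overline\Sigma$, is $\hat\phi_2$ on $\Sigma$, and is the characteristic function of $\cO_c$ elsewhere. The measure gives the local units of $\cO_c$ volume one.

The local integral is $1$ on $\overline\Sigma$. It is also $1$ at the primes dividing $c$, since $\chi$ is primitive and so the non-units contribute nothing. At $w\in\Sigma$ it is the inverse $\gamma$-factor, by the local functional equation. At the remaining primes it is the Euler factor.

The $\varepsilon$-factors away from $p$, and the powers of $2$, $c$ and $\sqrt D$ that occur, are interpolated by units. Comparison with \eqref{katz} for $a=b=j$ gives
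$$\cL^{\mathrm{Katz}}_c(\psi\chi)\big|_{X=0}\sim\cL^\ac(G,\chi)\prod_{w\in\Sigma\setminus\{v\}}\gamma_w(\Lambda^\ac\otimes\psi\chi).$$
By Theorem~\ref{gl1} and \eqref{gamma}, $F_c(\Lambda^\ac\otimes\psi\chi)\sim\cL^\ac(G,\chi)$. Specialize at the trivial character.
\end{proof}

\begin{coro}\label{seedb}
Suppose that $E[p]$ is reducible, that $\chi$ has order prime to $p$, and that $\cL(\chi)\ne0$. Then $\delta(\chi)=0$.
\end{coro}

\begin{proof}
Take $Q$ as in Theorem~\ref{rigid}. Substitute $(1+t)^{p^{b_i}}$ for the $i$-th generator of $\Gamma$. If the $b_i$ increase fast enough, then $\bF_\chi$ stays non-zero modulo $\varpi$. Now let $1+t$ be a root of unity of large $p$-power order. We obtain a character $\zeta$ of $\Gamma$, non-trivial on the inertia group at each $q\in Q$, with $\ord_p\bF_\chi(\zeta)<\ord_p\varpi$.

For almost all $n$, the ring class character $\chi'=\chi\cdot(\zeta\circ\Psi_n)$ has $c_{\chi'}=c_\chi Q_n$. Call this integer $c$. Modulo $\varpi$ and up to units,
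$$\bF_\chi(\zeta)\equiv F(\chi')\equiv F_c(\psi\chi')\,F_c(\psi^{-1}\epsilon\chi').$$
The last two factors have the same valuation. This follows from Poitou--Tate duality and conjugation by $\tau$, as the local complexes at $c$ have finite cohomology and Euler characteristic zero.

By (M1) we have $\bL_\chi(\zeta)\equiv\chi'(\cL_c(G))\pmod\varpi$. Proposition~\ref{eis} now gives $\ord_p\bF_\chi(\zeta)=2\ord_p\bL_\chi(\zeta)$. So $U_\chi$ is a unit, and $\delta(\chi)=0$.
\end{proof}

\subsection{The irreducible case}
In this section $E$ is semistable, $p\ge5$ does not divide $N$, the prime $2$ splits in $K$, and $E[p]$ is irreducible. By Ribet's level lowering theorem \cite{Ribet}, $E[p]$ is ramified at some prime dividing $N$. Its image therefore contains a transvection and equals $\mathrm{GL}_2(\F_p)$.

By a \emph{lift} we mean a newform $g$ of weight two, trivial character and square-free level prime to $pD$, with coefficients in $\Z_p$, whose Galois lattice $T_g$ reduces to $E[p]$.

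\begin{lem}\label{raise}
Let $c$ be prime to $Np$. There is a lift $g_0$ whose level is prime to $c$ and has only split prime factors. For every $n\ge1$ there is a lift $g_n$ whose level is prime to $c$ and has an inert prime factor, and such that $T_{g_n}/p^n\cong T_{g_0}/p^n$.
\end{lem}

\begin{proof}
Consider the minimally ramified deformations of $E[p]$ with determinant $\epsilon$ that are flat at $p$. Given a finite set $Z$ of primes $q\not\equiv\pm1\pmod p$, allow ramification at each $q\in Z$, but require the deformation there to be an extension of $1$ by $\epsilon$. Call these the deformations of type $Z$.

We use Ramakrishna's method \cite{Ram}, in the form modulo $p^n$ given in \cite{KR,Khare}. It shows that a deformation $\rho_n$ over $\Z/p^n$ of type $Z$ is also of type $Z'$, for some $Z'\supseteq Z$ whose universal ring is $\Z_p$. The new primes are chosen by Chebotarev conditions in extensions unramified outside $Np$ and $Z$. If no prime of $Z$ divides $D$, these extensions are disjoint from $K$, so the new primes can be taken split in $K$ and prime to $c$.

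The universal deformation lifts $\rho_n$ and is modular \cite{Wiles,TW}. It is ramified at each $q\in Z'$, by the Weil bound. So it comes from a lift whose level is divisible by these primes.

Applying this to $E[p]$ and $Z=\emptyset$ gives $g_0$ and a set $Z_0$. The image of Galois in $\mathrm{Aut}(T_{g_0})$ is $\mathrm{GL}_2(\Z_p)$. So there is an inert prime $q\nmid c$, with $q\not\equiv\pm1\pmod p$, whose Frobenius on $T_{g_0}/p^n$ has eigenvalues $q$ and $1$. Applying the construction to $T_{g_0}/p^n$ and $Z_0\cup\{q\}$ gives $g_n$.
\end{proof}

We assume from now on that $S$ contains the primes dividing the level of $g_0$. Fix a ring class character $\chi$ of order prime to $p$, with $c_\chi$ dividing the integer $c$ of the lemma. Let $g$ be a lift, and let $c'$ be a multiple of $c_\chi$, prime to $S$, such that $T_g$ is a $G_{c'}$-module. Let
$$\cL^{\mathrm{RS}}_{c'}(g)\in\wO[[\Gamma_K]]$$
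be the Rankin--Selberg $p$-adic $L$-function of \cite{CLW} for $T_g\otimes\Lambda_K\otimes\chi$, without the Euler factors at $c'$ and at $S\setminus\{p\}$. It is normalized by CM periods, and its range of interpolation is the one where the Bloch--Kato condition at $v$ is zero.

\begin{thm}[{Castella--Liu--Wan \cite[Thm.~8.2.1]{CLW}}]\label{clw}
Suppose that the level of the lift $g$ has an inert prime factor. Then $\cL^{\mathrm{RS}}_{c'}(g)$ divides $h(X)\,F^v_{c'}(T_g\otimes\Lambda_K\otimes\chi)$ for some non-zero $h\in\wO[[X]]$.
\end{thm}

The hypotheses in \cite{CLW} are met because $g$ has weight two and square-free level prime to $p$, some prime in its level is non-split, $2$ and $p$ split, and the residual representation is irreducible on $G_K$.

\begin{thm}[{Hsieh \cite[Thms.~A and B]{Hsieh}}]\label{hsieh}
The element $\cL^\ac(g_0,\chi)$ is non-zero modulo $\varpi$, and
$$\cL^{\mathrm{RS}}_{c_\chi}(g_0)\big|_{X=0}\sim\cL^\ac(g_0,\chi)^2\prod_{w\in\Sigma\setminus\{v\}}\gamma_w(T_{g_0}\otimes\Lambda^\ac\otimes\chi).$$
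\end{thm}

The first assertion requires residual irreducibility on $G_K$, and that $\chi$ have order prime to $p$ on the inertia groups at non-split primes. The second is the explicit Waldspurger formula for a form whose level has only split primes (see also \cite[\S3]{CH}). The factors $\gamma_w$ record the Euler factors that have been removed on the two sides.

\begin{lem}\label{cont}
Let $n$ be large enough, and let $c'$ be divisible by $D$ and suitable for $g_n$. Then $\cL^{\mathrm{RS}}_{c'}(g_n)$ and $\cL^{\mathrm{RS}}_{c'}(g_0)$ agree modulo $\varpi$ up to a unit.
\end{lem}

\begin{proof}
Let $\mathbf h$ be the Hida family with complex multiplication by $K$ attached to $\chi$. By the interpolation formulas, $\cL^{\mathrm{RS}}_{c'}(g)$ equals Hida's Rankin convolution \cite{Hida} of $\mathbf h$ and $g$, multiplied by a factor that depends only on $\mathbf h$ and by a unit; compare \cite[\S5.2]{JSW}.

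The convolution is formed as follows. Deplete $g$ at $S$ and $c'$. Multiply by an integral Eisenstein family, after applying an Atkin--Lehner operator of level prime to $p$. Take the ordinary projection and the trace to the tame level of $\mathbf h$. Finally, take the coefficient of $\mathbf h$.

All steps but the last are linear and preserve integrality. The last has a denominator that depends only on $\mathbf h$. The depletions of $g_n$ and $g_0$, viewed at a common level, are congruent modulo $p^n$. So the two functions are congruent modulo $p^{n-e}$, up to a unit, with $e$ independent of $n$ and $c'$.
\end{proof}

\begin{coro}\label{seeda}
If $\cL(\chi)\ne0$, then $\delta(\chi)=0$.
\end{coro}

\begin{proof}
Take $n$ and $c'$ as in Lemma~\ref{cont}, and let a bar denote reduction modulo $\varpi$. The Euler factors at $c'$ are non-zero in $\Lambda_K/\varpi$. By Theorem~\ref{hsieh} and Lemma~\ref{cont}, $\varpi$ does not divide $\cL^{\mathrm{RS}}_{c'}(g_n)$. So in Theorem~\ref{clw} we may take $\bar h\sim X^a$ for some $a$.

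The lattices $T_{g_n}$, $T_{g_0}$ and $T$ have the same reduction. Reduce the divisibility of Theorem~\ref{clw} modulo $\varpi$, replace $g_n$ by $g_0$, and cancel the Euler factors at $c'$ by means of \eqref{euler}. We find that
$$\overline{\cL}{}^{\mathrm{RS}}_{c_\chi}(g_0)\quad\text{divides}\quad X^a\,\overline F{}^v_{c_\chi}(T_{g_0}\otimes\Lambda_K\otimes\chi).$$
By Theorem~\ref{hsieh} the left side is prime to $X$, so we may take $a=0$. Now set $X=0$ and use Theorem~\ref{hsieh}, \eqref{gamma} and (M1). The conclusion is that $\overline\cL{}^\ac(f,\chi)^2$ is non-zero and divides $\overline F_{c_\chi}(T\otimes\Lambda^\ac\otimes\chi)$.

Let $\eta$ be a character of $\Gamma^\ac$ of large finite order. By Weierstrass preparation, $\cL(\chi\eta)\ne0$ and $2\ord_p\cL(\chi\eta)\le\ord_pF(\chi\eta)$. The character $\chi\eta$ is admissible, and its part of order prime to $p$ is $\chi$. So Theorem~\ref{rigid} gives first $\delta(\chi\eta)=0$ and then $\delta(\chi)=0$.
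\end{proof}

\section{Proof of the Main Theorem}\label{final}

\subsection{The upper bound}
Let $cp^k$ be the conductor of $H$, with $p\nmid c$, and let $S$ be the set of primes dividing $Np$. In case (a) with $E[p]$ irreducible, add to $S$ the primes in the level of the form $g_0$ of Lemma~\ref{raise}.

Let $\chi$ be a character of $\Gal(H/K)$. Then so is $\chi_0$, and $\chi$ is admissible by \eqref{tame}. By Proposition~\ref{defect}, $\cL(\chi)$ and $\cL(\chi_0)$ are non-zero. Theorem~\ref{rigid} gives $\delta(\chi)\ge0$. The inequality in Theorem~\ref{main} follows from Proposition~\ref{defect}.

\subsection{Equality}
By the same two results, it suffices to show that $\delta(\chi)=0$ for the characters of $\Gal(H/K)$ of order prime to $p$. In case (b) this is Corollary~\ref{seedb}. In case (a) we may therefore assume that $E[p]$ is irreducible, and then it is Corollary~\ref{seeda}.

In case (c), let $H_0/K$ be the largest subextension of $H/K$ of degree prime to $p$. Its Galois group has exponent at most two, so $H_0$ is a compositum of quadratic fields. Thus $\Res_{H_0/\Q}E$ is isogenous to a product of quadratic twists of $E$. By \eqref{rank}, each twist has analytic rank at most one.

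The main theorem of \cite{OAI} says that the Birch and Swinnerton-Dyer formula holds for every elliptic curve over $\Q$ whose $\ell^\infty$-Selmer group has corank at most one for some prime $\ell$. By the theorem of Gross--Zagier and Kolyvagin, it applies to these twists. The quotient of the two sides of the formula is invariant under isogeny and under restriction of scalars \cite{Milne}. So \eqref{bsd} holds for $H_0$. By Proposition~\ref{defect}, the numbers $\delta(\chi)$ for the characters of $\Gal(H_0/K)$ have sum zero. They are non-negative, so all of them vanish. This proves Theorem~\ref{main}.\qed

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{subfield}]
Put $H^+=H\cap\mathbb R$. The group $\Gal(H/\Q)$ is generalized dihedral, and $[H:K]$ is odd. Comparing permutation representations gives an isogeny between
$$\Res_{H/\Q}E\times E^2\qquad\text{and}\qquad(\Res_{H^+/\Q}E)^2\times\Res_{K/\Q}E.$$
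The formula holds over $\Q$ and over $K$ by \cite{OAI}. So the quotient of its two sides over $H$ is the square of the quotient over $H^+$. The former is a $p$-adic unit by Theorem~\ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{example}]
Here $N=37$, and the primes $2$, $11$ and $37$ split in $K=\Q(\sqrt{-7})$. For the parametrization of degree two, $c_E=\pm1$ and the Heegner point is $y_1=\pm(0,0)$ \cite{Zagier}. We have $a_{37}=-1$ and $\#E(\F_{11})=17$. The $x$-coordinate of $17y_1$ has denominator $(11\cdot139)^2$, so the $11$-adic logarithm of $y_1$ has valuation one.

Apply Proposition~\ref{bdp} with $p=11$ and $S=\{11,37\}$. It shows that $\cL(1)=\frac{38}{37}\cdot\frac{17}{11}\log_fy_1$ is a unit. Hence $\cL(\chi)$ is a unit for every character $\chi$ of $\Gal(K_n/K)$, and so $y_\chi\ne0$. By \eqref{gz}, the hypothesis \eqref{rank} holds for $K_n$. No inert prime ramifies in $K_n/K$. So case (a) of Theorem~\ref{main} applies to every split prime $p\ne2,37$.
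\end{proof}

\subsection{Some remarks on the hypotheses}\label{remarks}
One would like to prove \eqref{bsd} under \eqref{rank} alone. We indicate where the proof stops.
\begin{itemize}
\item[(i)] The hypothesis \eqref{split} enters the definitions of both $F(\chi)$ and $\cL(\chi)$. For non-split $p$ and a general character of order prime to $p$, we know no substitute for Theorem~\ref{clw}.
\item[(ii)] In case (a), semistability, good reduction at $p$ and the splitting of $2$ are inherited from \cite{CLW}. The bound $p\ge5$ is used for Lemmas~\ref{raise} and~\ref{cont}. None of these is needed for the upper bound.
\item[(iii)] If \eqref{tame} fails at $q$, then the factor $e_q$ in the proof of Theorem~\ref{rigid} vanishes modulo $\varpi$ in every tame family. The congruence between $\chi$ and $\chi_0$ then carries no information.
\item[(iv)] The hypothesis \eqref{H} lets us work on modular curves and compare forms through their $\sq$-expansions. We have not treated Shimura curves.
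\item[(v)] The assumption that $p$ is odd is used throughout.
\end{itemize}

\end{document}
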